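\documentclass[11pt]{amsart}
\usepackage{amssymb,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\title[Balanced embeddings and canonical metrics]{Balanced embeddings of toric varieties and canonical K\"ahler metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Part 1 constructs a polarized smooth toric threefold which is Chow polystable in every degree, although its K\"ahler class contains no extremal metric.

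Part 2 deforms it to a rational threefold with finite automorphism group which is Chow stable in every degree and K-stable, and which still has no K\"ahler metric of constant scalar curvature. Thus the converse of Donaldson's theorem on balanced embeddings is false, even for K-stable manifolds.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper compares two ways of choosing a preferred K\"ahler metric on a projective manifold, using toric varieties as the testing ground.

Lerman and Tolman \cite{LT}, extending work of Delzant \cite{Del}, showed that a labeled polytope determines a compact symplectic toric orbifold, and that this orbifold is a K\"ahler toric variety. As they point out, the polytope fixes the complex structure but not the metric. There are two classical ways to single out a metric, and each asks for a zero of a moment map. One can require constant scalar curvature (cscK). Or one can embed the variety by a power of the polarization and require the embedding to be balanced. The second problem is finite dimensional. By Zhang \cite{Z} it is solvable exactly when the embedded variety is Chow polystable.

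Yau \cite{Y} proposed that canonical metrics are governed by stability in the sense of geometric invariant theory. Donaldson \cite{D1} proved one direction for Mumford's notion of stability. If $(X,L)$ has a cscK metric and no infinitesimal automorphisms, then $(X,L^k)$ is Chow stable for all large $k$, and the balanced metrics converge to the cscK metric. He also showed that any smooth limit of the balanced metrics is cscK. This leaves the converse question: does Chow stability in all large degrees produce a cscK metric? We show that it does not.

\medskip
\noindent{\bf Theorem }{\em There is a polarized smooth toric threefold which has a balanced embedding in every degree and has no extremal metric.}

\medskip
\noindent{\bf Theorem }{\em There is a polarized smooth threefold with finite automorphism group which is Chow stable in every degree, is K-stable, and has no cscK metric.}
\medskip

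The closest earlier result is Liu's recent K-polystable fivefold without a cscK metric \cite{Liu}, which disproves the conjecture of \cite{D2}. It uses a mechanism found by Apostolov, Calderbank, Gauduchon and T\o nnesen-Friedman \cite{ACGT}: the Futaki invariant of a family of degenerations has a double zero at an irrational parameter. We borrow this mechanism. By itself it says nothing about Chow stability, because near such a zero the sign of the Chow weight is decided by the term {\em after} the Futaki invariant. Indeed, even K\"ahler--Einstein toric manifolds can be asymptotically Chow unstable \cite{OSY}. Keller and Ross \cite{KR} found ruled manifolds which are Chow stable in one degree but not asymptotically. On the positive side, uniform K-stability is now known to be equivalent to existence \cite{Tr}. We know of no earlier asymptotically Chow stable manifold without a cscK metric.

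The two main steps here are a criterion for Chow stability at a critical polytope (Proposition~\ref{criterion}), and a way of making the second order term as large as we like by cutting off tiny corners (Lemma~\ref{corner}). The precise statements need some terminology.

\begin{definition}
Let $L^k$ be very ample on $X$. The pair $(X,L^k)$ is {\em Chow polystable} if the Chow form of the embedded variety has a closed orbit under $\SL(H^0(X,L^k))$. It is {\em Chow stable} if, in addition, the stabilizer is finite.
\end{definition}

\begin{definition}
A normal ample test configuration for $(X,L)$ defines an increasing multiplicative filtration $F_\lambda H^0(X,L^k)$, $\lambda\in\Z$, for sufficiently divisible $k$; see \cite{BHJ1}. Write
$$
W(k)=\frac{\sum_\lambda \lambda\,\dim (F_\lambda/F_{\lambda-1})}{k\,\dim H^0(X,L^k)}=W_0+\frac{W_1}{k}+\cdots .
$$
The Donaldson--Futaki invariant is $2W_1$. The pair $(X,L)$ is {\em K-stable} if $W_1>0$ for every nontrivial normal ample test configuration, of any exponent.
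\end{definition}

\begin{theorem}\label{toric}
There are a smooth projective toric threefold $X_0$ and a very ample line bundle $L$ such that $(X_0,L^k)$ is Chow polystable for every $k\geq1$, and $c_1(L)$ contains no extremal K\"ahler metric.
\end{theorem}

\begin{theorem}\label{main}
The pair $(X_0,L)$ deforms to a polarized smooth rational threefold $(X,L)$ such that
\begin{enumerate}
\item $(X,L^k)$ is Chow stable for every $k\geq 1$; in particular $X$ has no nonzero holomorphic vector field;
\item $(X,L)$ is K-stable;
\item $c_1(L)$ contains no cscK metric.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{higher}
In every dimension $n\geq3$ there is a polarized manifold which is Chow stable in every degree and has no cscK metric.
\end{corollary}

The examples come from an existence argument, and we do not give numerical coordinates for them. We do not settle the question for surfaces, or for anticanonical polarizations.

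\part{Toric varieties}

\section{Lattice sums and Chow stability}\label{sums}

In this section we reduce Chow polystability of certain toric threefolds to the sign of one number.

Let $\Delta\subset\R^3$ be a Delzant polytope with rational vertices, and let $X_0$ be its toric manifold, with complex torus $\T$. The integer $k$ always runs over the multiples of a fixed $k_0$ for which $k_0\Delta$ is a lattice polytope, and $L^k$ is the line bundle of $k\Delta$. On a facet with primitive normal $n$, let $\sigma$ be Euclidean area divided by $|n|$. Put $A=\sigma(\partial\Delta)/|\Delta|$ and $\Delta_k=\Delta\cap k^{-1}\Z^3$, and define
\begin{align*}
\cD(f)&=\int_{\partial\Delta}f\,d\sigma-A\int_\Delta f, &
S_k(f)&=k^{-3}\sum_{p\in\Delta_k}f(p),\\
C_k(f)&=S_k(f)-\frac{S_k(1)}{|\Delta|}\int_\Delta f, &
B_k(f)&=k^{-2}\sum_{p\in\Delta_k\cap\partial\Delta}f(p).
\end{align*}
Here $\cD$ is Donaldson's functional \cite{D2}.

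We use coordinates $(t,x,y)$, and put $\tau=1/\sqrt8$. Let $\Gamma$ be the group of order eight generated by the sign changes of $x$ and $y$ and by $(t,x,y)\mapsto(-t,y,x)$.

\begin{definition}\label{critical}
The polytope $\Delta$ is {\em critical} if the following hold.
\begin{enumerate}
\item[(a)] It is invariant under $\Gamma$.
\item[(b)] For $t$ in a neighborhood of $[-\tau,\tau]$ it is given by $|x|\leq1-t$ and $|y|\leq 1+t$.
\item[(c)] We have $\cD(f)\geq0$ for every lower semicontinuous convex $f$ which is finite in the interior and integrable on $\partial\Delta$. Equality holds exactly for the functions
\begin{equation}\label{null}
f=\text{affine}+c_+(t-\tau)_++c_-(-t-\tau)_+,\qquad c_\pm\geq0.
\end{equation}
\end{enumerate}
\end{definition}

Consider any rational polytope satisfying (b). For sufficiently divisible $k$, and $s\in k^{-1}\Z$ near $\tau$, the sum $S_k((t-s)_+)$ is a polynomial in $s$ and $1/k$. This follows from Ehrhart's theorem with affine weights, applied above a fixed rational level, and direct summation in the slab (b). Let $e(s)$ be its coefficient of $k^{-2}$, and let $E$ be the coefficient of $k^{-2}$ in $S_k(1)$. Define
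$$
\Lambda(\Delta)=e(\tau)-\frac{E}{|\Delta|}\int_\Delta(t-\tau)_+ .
$$
If $s_k\in k^{-1}\Z$ tends to $\tau$, then
\begin{equation}\label{expansion}
C_k\big((t-s_k)_+\big)=\frac1{2k}\cD\big((t-s_k)_+\big)+\frac{\Lambda(\Delta)+o(1)}{k^2}.
\end{equation}
For a fixed smooth fan, lattice sums of affine functions are polynomial in $1/k$ and in the support numbers, on the closed cone of polytopes whose fans it refines \cite{KP}. Hence $\Lambda$ is continuous on that cone. In particular, a resolution of singularities by shallow enough cuts changes $\Lambda$ arbitrarily little.

\begin{lemma}\label{interpolation}
Let $\Delta$ be a Delzant polytope satisfying {\rm(b)}. For large $k$ there are signed measures $\nu_k$ on $\Delta_k$, of bounded total variation, and a constant $C$, with the following properties.
\begin{enumerate}
\item If $f\geq0$, then $\nu_k(f)\geq-C(S_k(f)+B_k(f))$.
\item If $f$ is continuous and convex, then
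$$
S_k(f)\geq\int_\Delta f+\frac1{2k}\int_{\partial\Delta}f\,d\sigma+\frac{\nu_k(f)}{k^2}.
$$
Equality holds for $f=(\pm t-s)_+$, with $s\in k^{-1}\Z$ near $\tau$.
\item If $f\geq0$ is continuous and convex, then
$$
\int_{\partial\Delta}f\,d\sigma\leq\Big(1+\frac Ck\Big)B_k(f),\qquad
S_k(f)-\int_\Delta f\geq\Big(\frac1{2k}-\frac C{k^2}\Big)B_k(f)-\frac C{k^2}S_k(f).
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Cover $\Delta$ by affine charts $z=(z_1,z_2,z_3)$ which preserve $k_0^{-1}\Z^3$ and in which $\Delta$ is defined by some of the inequalities $z_i\geq0$. Let $\{\chi_\alpha\}$ be a subordinate smooth partition of unity. By (b), we can arrange that $t$ is one of the coordinates of every chart which meets the planes $t=\pm\tau$.

For $p\in\Delta_k$ put
$$
h_p=\sum_\alpha\chi_\alpha\prod_{i=1}^3\big(1-k|z^\alpha_i-z^\alpha_i(p)|\big)_+ .
$$
For large $k$, the numbers $h_p(z)$ are nonnegative, sum to one, and have barycenter $z$. Hence $f\leq\sum f(p)h_p$ for convex $f$. Equality holds for $(\pm t-s)_+$, which is affine on each lattice cube that is used. Therefore
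\begin{equation}\label{jensen}
\int_\Delta f\leq k^{-3}\sum_p w(p)f(p),\qquad \int_{\partial\Delta}f\,d\sigma\leq k^{-2}\sum_p w'(p)f(p),
\end{equation}
where $w(p)=k^3\int_\Delta h_p$ and $w'(p)=k^2\int_{\partial\Delta}h_p\,d\sigma$.

If $p$ is interior, Taylor's formula and the symmetry of the hat functions give $w(p)=1+O(k^{-2})$, and $w'(p)=0$. If $p$ lies on exactly $j\geq1$ facets, then
$$
w(p)=2^{-j}+O(1/k),\qquad w'(p)=j\,2^{1-j}+O(1/k).
$$
Define $\nu_k(p)=k^{-1}\big(1-w(p)-\frac12w'(p)\big)$. It is $O(k^{-3})$ in the interior and $O(k^{-2})$ on open facets. On edges and vertices it is positive and $O(k^{-1})$. All the assertions follow from these estimates and \eqref{jensen}.
\end{proof}

\begin{proposition}\label{criterion}
If $\Delta$ is critical and $\Lambda(\Delta)>0$, then for all large $k$ we have $C_k(f)>0$ for every continuous convex $f$ which is not affine.
\end{proposition}

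\begin{proof}
By (a), both $C_k$ and $\cD$ vanish on affine functions. Suppose that $C_k(f_k)\leq0$ along a sequence of values of $k$, with $f_k$ not affine. Normalize so that $f_k\geq0$, $f_k(0)=0$ and $B_k(f_k)=1$.

{\em Step 1: the limit.} By (c) and Lemma~\ref{interpolation}(3),
$$
A\int_\Delta f_k\leq\int_{\partial\Delta}f_k\,d\sigma\leq1+o(1).
$$
Since $C_k(f_k)\le 0$, we have
\begin{equation}\label{upper}
S_k(f_k)\leq\big(1+A/2k+O(k^{-2})\big)\int_\Delta f_k .
\end{equation}
The second inequality in Lemma~\ref{interpolation}(3) now gives $1\leq A\int f_k+o(1)$. Thus $A\int f_k\to1$.

Pass to a subsequence which converges locally uniformly in the interior to a convex function $f$, and extend $f$ to the boundary by radial limits. Each $f_k$ increases along rays, so its integral over $\Delta\setminus(1-\eta)\Delta$ is $O(\eta)$, uniformly in $k$. Hence $A\int f=1$. By Fatou's lemma $\int_{\partial\Delta}f\,d\sigma\leq1$. By (c), equality holds and $f$ has the form \eqref{null}. The normalization forces the affine part to vanish and $c_++c_->0$.

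{\em Step 2: convergence up to the boundary.} We have $f_k(z)\geq f_k((1-\eta)z)$, and $f$ is uniformly continuous. So there are $\eta_k\to0$ such that $r_k=f_k-f+\eta_k\geq0$ on $\Delta$. Since $B_k(f_k)=1$ and $B_k(f)\to1$, we get $B_k(r_k)\to0$. By \eqref{upper}, $S_k(r_k)\to0$. Lemma~\ref{interpolation}(1) then gives $\nu_k(f_k)\geq\nu_k(f)-o(1)$.

{\em Step 3: the second order term.} By Lemma~\ref{interpolation}(2) and $\cD(f_k)\geq0$,
$$
k^2C_k(f_k)\geq\nu_k(f)-\frac E{|\Delta|}\int_\Delta f-o(1).
$$
Compare the equality case of Lemma~\ref{interpolation}(2) with \eqref{expansion}. It shows that
$$
\nu_k\big((t-\tau)_+\big)-\frac{E}{|\Delta|}\int_\Delta(t-\tau)_+\longrightarrow\Lambda(\Delta).
$$
By (a), the same holds for $(-t-\tau)_+$. Hence $\liminf k^2C_k(f_k)\geq(c_++c_-)\Lambda(\Delta)>0$, a contradiction.
\end{proof}

\begin{corollary}\label{toricchow}
If $\Delta$ is critical and $\Lambda(\Delta)>0$, then $(X_0,L^k)$ is Chow polystable for all large $k$, and $c_1(L)$ contains no extremal metric.
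\end{corollary}

\begin{proof}
A diagonal one-parameter subgroup of $\SL(H^0(L^k))$ is a function $\psi$ on $\Delta_k$ with sum zero. Let $f$ be the largest convex function below $\psi$. The Hilbert--Mumford weight of the Chow form is a positive multiple of $S_k(\psi-f)+C_k(f)$, with the sign for which stability means positivity \cite{KSZ,Ono}. By Proposition~\ref{criterion} it is positive unless $\psi$ is affine. If $\psi$ is affine, the subgroup acts through $\T$ and fixes the Chow form. So the orbit under the diagonal torus is closed. That torus is the centralizer of $\T$, and a vector fixed by a reductive subgroup has a closed orbit if its orbit under the centralizer is closed \cite{Lu2}.

By (a) the Futaki character vanishes, so an extremal metric would be cscK. By Calabi's theorem we could take it invariant under the compact torus. Then $\cD$ would be strictly positive on nonaffine convex functions \cite[Theorem 4.6]{CLS}, contrary to \eqref{null}.
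\end{proof}

\section{Models and their slices}\label{models}

In this section we describe a family of Delzant polytopes, and show that a member of it is critical once two rational numbers vanish. From now on $A=48/23$. Those two conditions will force $A=\sigma(\partial\Delta)/|\Delta|$.

Fix an integer $M$ and rational numbers
$$
\tau<t_1<t_2<u_1<\dots<u_{M-2}<T,
$$
with $T$ close to $\tau$. Let $a(t)$ be the continuous concave function which equals $1-t$ for $t\leq t_1$, has slope $-3/2$ on $[t_1,t_2]$, and has slope $-2-\#\{i\mid u_i<t\}$ on $[t_2,T]$. Assume $a(T)>0$, and put $b(t)=a(-t)$. The associated {\em model} is
$$
\Delta^\circ=\{(t,x,y)\mid |t|\leq T,\ |x|\leq a(t),\ |y|\leq b(t)\}.
$$
For $t\geq0$ we have $b(t)=1+t$. The primitive inner normals of the facets on $x=a(t)$ are, in order,
$$
(-1,-1,0),\ (-3,-2,0),\ (-2,-1,0),\ (-3,-1,0),\ \dots,\ (-M,-1,0).
$$
Consecutive ones form a lattice basis together with $(1,0,\pm1)$. So does the last one with $(-1,0,0)$ and $(1,0,\pm1)$. Hence $\Delta^\circ$ is Delzant, and it satisfies (a) and (b).

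At a vertex, let $z_1,z_2,z_3$ be the lattice distances to the three facets. Given a small rational $\eps>0$ and a positive integer $q$, a {\em truncation} of $\Delta^\circ$ is obtained by performing the following operations $\Gamma$-invariantly.
\begin{enumerate}
\item[(i)] At the eight vertices on the levels $\pm t_2$, impose $z_1+z_2+z_3\geq\eps$.
\item[(ii)] At the eight vertices on the levels $\pm t_1$, impose $(q+1)z_1+qz_2+qz_3\geq q\eps$.
\item[(iii)] Resolve the singularities created by (ii), by shallow rational cuts along singular faces \cite[Theorem 11.1.9]{Cox}.
\end{enumerate}
The result is Delzant. It differs from $\Delta^\circ$ only within distance $O(\eps)$ of these sixteen vertices. The normal of each new facet lies inside the normal cone of one of the vertices, so its $x$ and $y$ components are nonzero.

Let $\Delta$ be a model or a truncation, and let $\Delta_t\subset\R^2$ be its slice at level $t$. Away from the two end facets, $\sigma=dt\otimes\sigma_t$. On the edge cut out by a facet with primitive normal $(n_t,n')$, the measure $\sigma_t$ is arc length divided by $|n'|\geq1$.

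\begin{lemma}\label{slice}
Suppose that $T-\tau$ is small, that $\eps$ is small in terms of $t_1,t_2,u_1$, and that the cuts {\rm(iii)} are shallow in terms of $\eps$ and $q$. Let $g\geq0$ be a convex function on $\Delta_t$, even in $x$ and in $y$, with $g(0)=0$. Then
$$
\int_{\partial\Delta_t}g\,d\sigma_t\geq2.1\int_{\Delta_t}g.
$$
\end{lemma}

\begin{proof}
We may assume $t\geq0$. Note that $g$ increases with $|x|$ and with $|y|$. Let $n(t)$ be $2$ on $(t_1,t_2)$ and $1$ elsewhere.

First suppose that $\Delta_t$ is the rectangle $[-a,a]\times[-b,b]$. Let $I$, $I_x$, $I_y$ be the means of $g$ over the rectangle, over the side $x=a$, and over the side $y=b$. Monotonicity gives $I_x,I_y\geq I$. Convexity along rays gives $I_x+I_y\geq3I$. With $\alpha=1/(na)$ and $\beta=1/b$, we obtain
$$
\int_{\partial\Delta_t}g\,d\sigma_t=4ab\,(\alpha I_x+\beta I_y)\geq\big(\alpha+\beta+\min(\alpha,\beta)\big)\int_{\Delta_t}g .
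$$
If $n=1$, the constant is at least $\frac1{1-t}+\frac2{1+t}>2.7$. If $n=2$, it is close to $\frac1{2(1-\tau)}+\frac2{1+\tau}>2.25$. So it always exceeds $2.2$.

Next let $Y$ be a slice after (i) and (ii). Each corner has been cut off by one segment, joining $(a,b')$ to $(a',b)$ in the first quadrant, with $a-a'$ and $b-b'$ of order $\eps$. Let $S(g)$ be the $\sigma_t$-integral of $g$ over what remains of the four sides. We divide $Y$ into three kinds of pieces.
\begin{itemize}
\item On $[-a',a']\times[-b',b']$, the previous case and monotonicity give $(2.2-O(\eps))\int g\leq S(g)$.
\item On the four adjacent strips, monotonicity gives $\int g\leq O(\eps)S(g)$.
\item The triangle with vertices $(a',b')$, $(a,b')$, $(a',b)$ is covered by the chords from $(a,b'-\theta(b-b'))$ to $(a'-\theta(a-a'),b)$, for $0\leq\theta\leq1$. On each chord, $g$ is at most the sum of its values at the ends. So here too $\int g\leq O(\eps)S(g)$.
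\end{itemize}
Hence $S(g)\geq2.15\int_Yg$ for small $\eps$, whatever $q$ is.

Finally let $Y'\subset Y$ be the slice after (iii). Given $\eta>0$, take the cuts so shallow that $(1-\eta)Y\subset Y'$, and that each of the four sides keeps the middle fraction $1-\eta$ of its length. Apply the last inequality to $z\mapsto g((1-\eta)z)$. By monotonicity,
$$
2.15\int_{(1-\eta)Y}g\leq\int_{\partial Y'}g\,d\sigma_t .
$$
The rest of $Y'$ lies in $Y'\setminus(1-\eta)Y'$. The integral of $g$ over it is at most $C\eta\int_{\partial Y'}g\,d\sigma_t$, where $C$ depends only on the normals. Choose $\eta$ small in terms of $C$.
\end{proof}

Let $\rho$ be the push-forward of $\sigma-A\cdot(\text{Lebesgue measure})$ to the $t$ axis. It is even. For a model, and $t\geq0$, it has density
\begin{equation}\label{density}
4\big(b/n+a-Aab\big),
\end{equation}
and an atom of mass $4a(T)b(T)$ at $T$. On $[-t_1,t_1]$ the density is
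\begin{equation}\label{F0}
\frac{192t^2-8}{23}=F_0''(t),\qquad\text{where } F_0(t)=\frac{16}{23}\Big(t^2-\frac18\Big)^2 .
\end{equation}
Define the {\em defect} of $\Delta$ to be
$$
\Big(\int_{[\tau,T]}d\rho,\ \int_{[\tau,T]}t\,d\rho\Big).
$$
Since $F_0(\tau)=F_0'(\tau)=0$, the defect lies in $\Q^2$.

\begin{lemma}\label{iscritical}
Under the hypotheses of Lemma~\ref{slice}, a truncation with zero defect is critical.
\end{lemma}

\begin{proof}
By \eqref{F0}, $\rho$ has zero mass and zero moment on $[-\tau,\tau]$. So $\rho$ annihilates affine functions, and $A=\sigma(\partial\Delta)/|\Delta|$.

Put $F(s)=\int(t-s)_+\,d\rho$. This is an even function with $F''=\rho$ on $(-T,T)$, and $F=F_0$ near $[-\tau,\tau]$. We claim that $F>0$ on $(\tau,T)$. The density \eqref{density} is positive on $(\tau,t_1)$. On $(t_1,t_2)$ it is close to $\frac{16}{23}-2(1+\tau)<0$. On $(t_2,T)$ it is at least $F_0''>0$, because $a\leq1-t$ and $Ab>1$. Truncation changes the density by $O(\eps)$, and only near $t_1$ and $t_2$, so it keeps these signs. Since $F$ vanishes at $\tau$ and at $T$, with $F'(\tau)=0$ and $F'(T^-)<0$, it is positive on the first and last intervals. It is concave on the middle one. This proves the claim.

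Now let $f$ be as in (c). Let $\bar f$ be its average over the sign changes of $x$ and $y$. Put $\varphi(t)=f(t,0,0)$ and $g=\bar f-\varphi\geq0$. By Lemma~\ref{slice},
$$
\cD(f)=\cD(\bar f)\geq\int\varphi\,d\rho+(2.1-A)\int_\Delta g=\int F\varphi''+(2.1-A)\int_\Delta g\geq0 .
$$
If $\cD(f)=0$, then $\varphi''$ is supported at $\pm\tau$, and $g=0$. A convex function on a slice whose symmetrization is constant is affine. So $f=\varphi(t)+c_1(t)x+c_2(t)y$. The Hessian of $f$ is semidefinite and $f_{xx}=f_{yy}=0$, so $c_1$ and $c_2$ are constant. Thus $f$ has the form \eqref{null}. Conversely, $\cD((\pm t-\tau)_+)=F(\tau)=0$.
\end{proof}

\section{Existence}

In this section we find a critical polytope with $\Lambda>0$. We first show that the defect can be prescribed exactly.

\begin{lemma}\label{balance}
For every large $M$ there are a family of models and a neighborhood $\mathcal U$ of $0$ in $\R^2$ with the following properties.
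\begin{enumerate}
\item The models differ only in the positions of $u_2,\dots,u_{193}$.
\item Every rational point of $\mathcal U$ is the defect of one of them.
\item $T-\tau=O(1/M)$, and the mean of $(t-\tau)_+$ over each model is less than $(t_1-\tau)/3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\delta=1/M$, $t_1=\tau+s_1\delta$ and $t_2=t_1+s_2\delta$. For the moment $s_1,s_2>0$ are real. Place all the $u_i$ in $(t_2,t_2+\delta^3)$, at fixed rational distances from $t_2$. Let $u_2,\dots,u_{193}$ be the points $u\pm d_j$, $1\leq j\leq96$, where $u=t_2+\delta^3/2$ and $0<d_j<\delta^3/8$. Keep the other $u_i$ at distance more than $\delta^3/4$ from $u$. Choose the $d_j$ so that $(\sum d_j^2,\sum d_j^4)$ is a rational point of the open set $U$ of Lemma~\ref{powers}. Define $T$ by $a(T)=\delta^2$.

Rescale $t-t_2$ by $1/\delta$, and let $M\to\infty$. The density of $\rho$ tends to $\kappa_+=16/23$ on an interval of length $s_1$, and to $-\kappa_-=\kappa_+-2(1+\tau)$ on an interval of length $s_2$. It then tends to a positive function on $[0,1-\tau]$, which does not depend on $s_1,s_2$. Let $m_0,m_1>0$ be the mass and first moment of this function. The atom at $T$ is negligible. So the mass of $\rho$ on $[\tau,T]$ divided by $\delta$, and its moment about $t_2$ divided by $\delta^2$, converge locally uniformly to
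$$
\kappa_+s_1-\kappa_-s_2+m_0\qquad\text{and}\qquad
-\kappa_+s_1\big(s_2+\tfrac12s_1\big)+\tfrac12\kappa_-s_2^2+m_1 .
$$
Use the vanishing of the first expression to eliminate $s_2$. The second becomes
$$
m_1+\frac{m_0^2}{2\kappa_-}-\Big(\frac{\kappa_+^2}{2\kappa_-}+\frac{\kappa_+}2\Big)s_1^2 ,
$$
which has a simple positive root. So the limiting system has a nondegenerate zero. By degree theory, for large $M$ the defect vanishes at a nearby real point $(s_1,s_2)$. There $t_1-\tau$ has order $\delta$, while the mean of $(t-\tau)_+$ is $O(\delta^2)$. This gives (3).

Now vary the $d_j$. This does not change $T$ or $a(T)$. By \eqref{density}, a corner of $a$ at the point $s$ contributes to $\int\psi\,d\rho$ a polynomial $G_\psi(s)$ with
$$
G_\psi''(s)=4(Ab(s)-1)\psi(s).
$$
Take $\psi=1$ and $\psi=t-u$, and expand about $u$. The mass and the moment about $u$ are equal to
$$
\text{const}+4(Ab(u)-1)\sum d_j^2\qquad\text{and}\qquad\text{const}+\tfrac23A\sum d_j^4 .
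$$
So the defect is an invertible affine function of $(\sum d_j^2,\sum d_j^4)$. The image of $U$ is an open set containing $0$. This remains true when $t_1,t_2$ are replaced by nearby rational numbers, and the affine function is then defined over $\Q$. Now (2) follows from Lemma~\ref{powers}.
\end{proof}

The next lemma is the purpose of the cut (ii). The effect it measures is the one behind the Dedekind sums in the linear coefficient of an Ehrhart polynomial \cite{Po}.

\begin{lemma}\label{corner}
Let $f$ be an affine function on $\R^3$, let $\kappa>0$ be rational, and put $\eps=\kappa/q$. For sufficiently divisible $k$, consider $k^{-3}\sum f(z)$, summed over the points $z\in k^{-1}\Z^3_{\geq0}$ with $(q+1)z_1+qz_2+qz_3<q\eps$. Its coefficient of $k^{-2}$ tends to $-\kappa f(0)/12$ as $q\to\infty$.
\end{lemma}

\begin{proof}
Put $h=1/k$, and assume that $q+1$ divides $k\eps$. The points with $z_1=ih$ are those with $k(z_2+z_3)\leq m-1$, where $m=k\eps-i-\lfloor i/q\rfloor$. There are $m(m+1)/2$ of them, and their centroid has $z_2=z_3=(m-1)h/3$. The index runs over $0\leq i<k\eps q/(q+1)$, which is a whole number of periods of $\theta_i=i/q-\lfloor i/q\rfloor$. So the sum equals
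$$
h\sum_iG\big(ih,\ Z(ih)+h\theta_i,\ h\big),
$$
where
$$
Z(p)=\eps-(1+1/q)p,\qquad G(p,z,h)=\tfrac12z(z+h)\,f\big(p,\tfrac{z-h}3,\tfrac{z-h}3\big).
$$
By Taylor's formula the summand is $G_0(ih)+hG_1(ih)+h\theta_i\Psi(ih)+O(h^2)$, where $\Psi(p)=\partial_zG(p,Z(p),0)$. The functions $G_0'$, $G_1$ and $\Psi$ are $O(\eps)$, uniformly in $q$, on an interval of length less than $\eps$.

If we replace $\theta_i$ by its mean $\bar\theta$, the Euler--Maclaurin formula shows that the coefficient of $h^2$ is $O(\eps)$. The remaining term is $h^2\sum_i(\theta_i-\bar\theta)\Psi(ih)$. Over one period,
$$
\sum(\theta_i-\bar\theta)=0,\qquad \sum i(\theta_i-\bar\theta)=\frac{q^2-1}{12}.
$$
Hence, as $h\to0$,
$$
\sum_i(\theta_i-\bar\theta)\Psi(ih)\longrightarrow\frac{q^2-1}{12q}\int\Psi'=-\frac{q^2-1}{12q}\,\Psi(0),
$$
because $\Psi$ vanishes at the other end of the interval. Finally $\Psi(0)=\eps f(0)+O(\eps^2)$.
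\end{proof}

\begin{proposition}\label{exists}
There is a truncation $\Delta$ which is critical and has $\Lambda(\Delta)>0$.
\end{proposition}

\begin{proof}
Fix a large $M$ and the family of Lemma~\ref{balance}. Its members have the same fan and bounded support numbers, so $|\Lambda|\leq\Lambda_0$ on the family for some $\Lambda_0$. Choose a rational $\kappa>9\Lambda_0/(t_1-\tau)$, and put $\eps=\kappa/q$.

Let $q\to\infty$. The cuts (i) change $\Lambda$ by $o(1)$. By Lemma~\ref{corner}, the cuts (ii) increase $e(\tau)$ by $4\kappa(t_1-\tau)/12+o(1)$, and increase $E$ by $8\kappa/12+o(1)$. By Lemma~\ref{balance}(3), they therefore increase $\Lambda$ by at least $\kappa(t_1-\tau)/9-o(1)$. So for large $q$, and shallow enough cuts (iii), every truncated member of the family has $\Lambda>0$ and satisfies Lemma~\ref{slice}.

Truncation takes place away from the levels $u_2,\dots,u_{193}$. It thus adds the same rational vector to the defect of each member, and this vector tends to zero with $\eps$. By Lemma~\ref{balance}(2), some truncated member has zero defect. It is critical by Lemma~\ref{iscritical}.
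\end{proof}

\begin{proof}[Proof of Theorem~\ref{toric}]
Combine Proposition~\ref{exists} with Corollary~\ref{toricchow}, and replace $L$ by a suitable multiple.
\end{proof}

\part{Deformations}

\section{Removing the symmetries}\label{deform}

In this section we move four blown-up points of $X_0$ into general position. We show that this gives Chow stability, and that the obstruction to a cscK metric survives. Until the end of the paper, $\Delta$ is the polytope of Proposition~\ref{exists}.

Let $\Delta'$ be obtained from $\Delta$ by undoing the four cuts (i) at the level $-t_2$. Let $(X',L')$ be its toric manifold, and let $U_1,\dots,U_4\cong\C^3$ be the invariant charts at the four restored vertices. Let $B\subset\prod U_i=\C^{12}$ be the set of quadruples of distinct points. For $p\in B$, let $X_p$ be the blow-up of $X'$ at these points, with $L=L'-\eps\sum E_i$, where the $E_i$ are the exceptional divisors. For $p=0$ we recover $(X_0,L)$.

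The family is defined over $\Q$, and $\T$ acts on it. Call $p$ {\em generic} if its twelve coordinates are algebraically independent over $\Q$. Generic points have full measure, and they are all conjugate under $\Aut(\C)$. So an algebraic property of $(X_p,L)$ which holds at one generic point holds at all of them. For example, $L$ is ample for generic $p$.

\begin{lemma}\label{aut}
We have $\Aut^0(X_0)=\T$, and $X_p\not\cong X_0$ for $p\neq0$. The weights of $\T$ on $\C^{12}$ positively span $\R^3$.
\end{lemma}

\begin{proof}
The fans of $X'$ and $X_0$ contain the rays through
$$
(\pm1,0,0),\quad(-1,\pm1,0),\quad(-2,\pm1,0),\quad(1,0,\pm1),\quad(2,0,\pm1).
$$
Every nonzero vector pairs negatively with at least two of these. So there are no Demazure roots, and $\Aut^0(X')=\Aut^0(X_0)=\T$. The group $\Aut^0(X_p)$ is the identity component of the stabilizer of $p$ in $\T$, which has smaller dimension if $p\neq0$.

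Up to an overall sign, the weights are the edge directions at the four vertices, and they span $\R^3$. The sum of the four images of an edge direction under the sign changes is a multiple of $(1,0,0)$. Both positive and negative multiples occur. Hence some strictly positive combination of all the weights is zero.
\end{proof}

The next proof is a finite dimensional version of the slice argument used for cscK deformations in \cite{Sz1}.

\begin{proposition}\label{chow}
If $(X_0,L^k)$ is Chow polystable and $p$ is generic, then $(X_p,L^k)$ is Chow stable.
\end{proposition}

\begin{proof}
Near $p=0$ the bundle $L^k$ is very ample and has no higher cohomology. Trivialize the spaces $H^0(X_p,L^k)$ near $0$, holomorphically and equivariantly for the compact torus. By (a), $\T$ maps into $G=\SL(H^0(X_0,L^k))$. The Chow forms give an equivariant holomorphic germ $p\mapsto c(p)$, with values in a representation $V$ of $G$. The orbit $G\cdot c(0)$ is closed, and by Lemma~\ref{aut} its stabilizer $H$ has identity component $\T$.

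Choose $H$-invariant complements $N$ to $\mathfrak g\cdot c(0)$ in $V$, and $\mathfrak m$ to $\mathfrak h$ in $\mathfrak g$. By the inverse function theorem we can write, uniquely near $0$,
$$
c(p)=\exp(\xi(p))\cdot\big(c(0)+v(p)\big),\qquad \xi(p)\in\mathfrak m,\quad v(p)\in N,
$$
and $v$ is equivariant. By Luna's slice theorem \cite{Lu1}, for small $v$ the point $c(0)+v$ has a closed $G$-orbit and finite stabilizer whenever $v$ has a closed $\T$-orbit and finite stabilizer. This holds if the weights of the nonzero components of $v$ positively span $\R^3$.

Consider a coordinate axis of $\C^{12}$, of weight $\chi$. The germ $v$ does not vanish identically on it, since otherwise $X_p\cong X_0$ there. So some component of $v$, whose weight is a positive multiple of $\chi$, is not identically zero. At almost every small $p$ these twelve components are all nonzero. Lemma~\ref{aut} finishes the proof.
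\end{proof}

For a test configuration, let $J$ be the difference between $W_0$ and the minimum of the limiting distribution of the numbers $\lambda/k$. This is the non-Archimedean $J$-functional of \cite{BHJ1}. We use the following theorem \cite{BDL,BHJ2}: {\em if a manifold without holomorphic vector fields has a cscK metric in $c_1(L)$, then there is $c>0$ such that $W_1\geq cJ$ for all normal ample test configurations.}

\begin{proposition}\label{nometric}
For generic $p$, the class $c_1(L)$ on $X_p$ contains no cscK metric.
\end{proposition}

\begin{proof}
Let $s$ be rational and close to $\tau$. Let $\cX'$ be the toric test configuration of $(X',L')$ given by $(t-s)_+$. This function vanishes near the four restored vertices. So $\cX'$ contains $(\bigcup U_i)\times\C$ as an open set, on which it is the trivial configuration.

Blow up the four disjoint sections $\{p_i\}\times\C$, and subtract $\eps$ times the exceptional divisors from the polarization. This gives a flat family over $B$ of normal $\C^*$-varieties. At $p=0$ it is the ample toric test configuration of $(X_0,L)$ given by $(t-s)_+$. Ampleness is an open condition, and the weights are constant in the family. So for generic $p$ we get a normal ample test configuration of $(X_p,L)$ with
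$$
W_1=\frac{F_0(s)}{2|\Delta|},\qquad J=\frac1{|\Delta|}\int_\Delta(t-s)_+ .
$$
As $s\to\tau$, the first number tends to zero and the second does not. By Proposition~\ref{chow}, $X_p$ has no holomorphic vector fields. The theorem quoted above gives the result.
\end{proof}

\section{K-stability}

In this section we show that the vanishing just found is not attained by any test configuration. The idea of specializing a filtration to a torus invariant one comes from \cite{Sz2,CS}, and is also used in \cite{Liu}. Here we specialize the variety at the same time.

Fix a generic $p$, and a normal ample test configuration of $(X_p,L)$ with $W_1\leq0$. We must show that it is trivial. Throughout, $k$ runs over the multiples of a sufficiently divisible integer $r$.

The configuration is defined over a finitely generated field which contains the coordinates of $p$. Send these coordinates to algebraically independent power series without constant term, and extend to an embedding into the Puiseux series. After renaming the variable, we have a test configuration over $K=\C((\pi))$, and a point of $B$ over $\cO=\C[[\pi]]$ which reduces to $0$.

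Let $R=\bigoplus R_k$ be the section ring over $\cO$. Each $R_k$ is free, and $R_k/\pi R_k=H^0(X_0,L^k)$. Intersect the filtration with $R$, and let $\bar F$ be its image in $R/\pi R$. Then $\bar F$ is multiplicative and linearly bounded, and its steps have the original dimensions.

A nonzero element of $H^0(X_0,L^k)$ has a lexicographically largest exponent $m\in k\Delta\cap\Z^3$. Define
$$
g_k(m)=\min\{\lambda\mid m\text{ is the largest exponent of an element of }\bar F_\lambda\}.
$$
The function $g$ is integer valued and subadditive, and $\dim\bar F_\lambda=\#\{m\mid g_k(m)\leq\lambda\}$. Let $f$ be the largest lower semicontinuous convex function on $\Delta$ with $kf(m/k)\leq g_k(m)$ for all $k$ and $m$. It is bounded, and hence continuous because $\Delta$ is a polytope. By \cite{BC,WN}, $W_0$ is the mean of $f$ over $\Delta$.

\begin{lemma}\label{affine}
The function $f$ is affine, the numbers $\ell(k,m)=kf(m/k)$ are integers, and $g_k(m)=\ell(k,m)$ for all but $o(k^3)$ exponents $m$.
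\end{lemma}

\begin{proof}
Put $P(k)=\sum_m\big(g_k(m)-kf(m/k)\big)\geq0$. By Lemma~\ref{interpolation}(2),
$$
S_k(1)\,\big(W(k)-W_0\big)=C_k(f)+\frac{P(k)}{k^4}\geq\frac{\cD(f)}{2k}+\frac{P(k)}{k^4}-O(k^{-2}).
$$
Since $W_1\leq0$ and $\cD(f)\geq0$, we get $\cD(f)=0$ and $P(k)=o(k^3)$. So $f$ has the form \eqref{null}, and the average distance from $kf(m/k)$ to $\Z$ tends to zero.

Suppose that $f=\langle\xi,\cdot\rangle+c$ on an open set. Comparing neighboring lattice points gives $\xi\in\Z^3$. Then the distance from $kc$ to $\Z$ tends to zero along all multiples of $r$, so $rc\in\Z$. Apply this on both sides of the planes $t=\pm\tau$. We find that $c_\pm$ and $c_\pm\tau$ are rational, so $c_\pm=0$. The last assertion follows from $P(k)=o(k^3)$.
\end{proof}

\begin{lemma}\label{noloss}
We have $W(k)=W_0$ for all $k$.
\end{lemma}

\begin{proof}
Let $Q=\bigoplus Q_{k,\lambda}$ be the associated graded ring of $R$. It is free over $\cO$. Put $Q_K=Q\otimes K$. All elements considered below are nonzero and bihomogeneous.

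The central fiber of a normal test configuration has pure dimension three and no embedded points. Its section ring contains $Q_K$, and agrees with it in large degrees. Hence for each $u\in Q_K$ there is $c>0$ such that
\begin{equation}\label{big}
\dim uQ_{K,l}\geq c\,l^3\qquad\text{for large }l.
\end{equation}

Write $u\in Q_{K,k,\lambda}$ as $\pi^ju'$, where $u'\in Q$ has nonzero reduction. Among the representatives in $\bar F_\lambda$ of that reduction, take one whose largest exponent $m$ is least. Put $\nu(u)=(j,m)$, and call $m$ the exponent of $u$. The exponents which occur in $Q_{K,k,\lambda}$ are exactly those with $g_k(m)=\lambda$. In a bigraded subspace of $Q_{K,k}$, the number of exponents equals the dimension, as one sees by saturating and reducing modulo $\pi$.

Call $u$ {\em good} if $g_k(m)=\ell(k,m)$. Since $g$ is subadditive and $g\geq\ell$, a product of good elements is nonzero and good, and $\nu$ is additive on good elements.

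{\em For every $u$ there is a good $e$ such that $ue$ is good.} Indeed, choose one good element of $Q_{l}$ for each good exponent. They span a subspace of $Q_{K,l}$ of codimension $o(l^3)$, all of whose bihomogeneous elements are good. By \eqref{big}, its image under multiplication by $u$ has dimension at least $cl^3-o(l^3)$. For large $l$ this exceeds the number of bad exponents in degree $k+l$.

Define $\tilde\nu(u)=\nu(ue)-\nu(e)\in\Z\times\Z^3$. This does not depend on $e$, is additive, and agrees with $\nu$ on good elements. Its exponent $m$ satisfies $\ell(k,m)=\lambda$. A single $e$ serves for any finite set of elements. So on each $Q_{K,k,\lambda}$ the first component of $\tilde\nu$ is an ultrametric norm. As $K$ is complete, the unit ball is an $\cO$-lattice. On the reduction of this lattice, the second component is a valuation with one dimensional leaves. Therefore $\tilde\nu$ has exactly $\dim Q_{K,k,\lambda}$ exponents on $Q_{K,k,\lambda}$.

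Let $\Sigma_k$ be the set of all exponents of $\tilde\nu$ in degree $k$. We have shown that
$$
\#\Sigma_k=\#(k\Delta\cap\Z^3),\qquad \Sigma_k+\Sigma_l\subset\Sigma_{k+l},
$$
and that $\Sigma_l$ contains all but $o(l^3)$ lattice points of $l\Delta$. Suppose that some $m\in\Sigma_k$ lies outside $k\Delta$, and take $l=2jk$. Then $\Sigma_l$ also contains $jm+\Sigma_{jk}$. This set fills up $\frac l2(\Delta+m/k)$ except for $o(l^3)$ points, and a fixed positive fraction of that polytope lies outside $l\Delta$. So $\Sigma_l$ is too large, a contradiction.

Thus $\Sigma_k=k\Delta\cap\Z^3$, and
$$
\sum_\lambda\lambda\dim Q_{K,k,\lambda}=\sum_{m\in k\Delta\cap\Z^3}\ell(k,m).
$$
By (a), the mean of $f$ over $\Delta_k$ and its mean over $\Delta$ both equal $f(0)$. Hence $W(k)=f(0)=W_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $X=X_p$ with $p$ generic, and replace $L$ by the multiple used in Theorem~\ref{toric}. Part (1) is Proposition~\ref{chow}, and part (3) is Proposition~\ref{nometric}.

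For (2), consider a normal ample test configuration with $W_1\leq0$. For sufficiently divisible $k$ it is induced by a one-parameter subgroup of the general linear group of $H^0(X,L^k)$. The Hilbert--Mumford weight of the Chow form, for the trace free part of this subgroup, is a positive multiple of $W(k)-W_0$ \cite{Mu,RT}. It is zero by Lemma~\ref{noloss}. Since $(X,L^k)$ is Chow stable, the subgroup acts by scalars. So the configuration is trivial.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{higher}]
Multiply $X$ by $n-3$ curves of genus two, polarized by line bundles of large degree. Such curves are Chow stable in every degree \cite{Mu}. A Segre product of balanced embeddings is balanced, and the product has no holomorphic vector fields. So it is Chow stable in every degree. Multiplying the test configurations of Proposition~\ref{nometric} by the curves does not change $W_1$ or $J$. Hence there is no cscK metric.
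\end{proof}

\appendix

\section{Sums of squares and fourth powers}

In this section we prove the arithmetic fact used in Lemma~\ref{balance}. The argument is Liouville's, from his solution of Waring's problem for fourth powers.

\begin{lemma}\label{powers}
For every $\eta>0$ there is a nonempty open set $U\subset\R^2$, each rational point of which has the form $(\sum d_j^2,\sum d_j^4)$ for $96$ distinct rational numbers $d_j\in(0,\eta)$.
\end{lemma}

\begin{proof}
By Lagrange's theorem, every positive rational $c$ is a sum $x_1^2+\dots+x_4^2$ of rational squares. By stereographic projection, such quadruples are dense in the sphere. The twelve numbers $|x_i\pm x_j|$, $i<j$, have sum of squares $6c$ and sum of fourth powers $6c^2$.

Let
$$
U=\{(D_2,D_4)\mid0<D_2<\eta^2,\ \ D_2^2/48<D_4<5D_2^2/192\}.
$$
Given a rational point of $U$, put $c_0=D_2/48$, and write $(D_4-48c_0^2)/12=e_1^2+\dots+e_4^2$ with $e_i\in\Q$. Then $|e_i|<c_0$. Apply the first paragraph to each of the eight positive numbers $c_0\pm e_i$. This gives $96$ numbers with sum of squares $48c_0=D_2$, and sum of fourth powers $48c_0^2+12\sum e_i^2=D_4$. Each is less than $\eta$. By density, we can choose the eight quadruples in turn so that the $96$ numbers are distinct and nonzero.
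\end{proof}

\end{document}
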